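\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}[1]{\hspace*{#1em}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{protocol}[theorem]{Protocol}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The traceable veto:\\ fair coin flipping beyond majority}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When $n$ parties flip a coin in $r$ rounds and all but one of them may cheat, the majority protocol of 1985 keeps the bias down to $O(n/\sqrt r)$. It has remained the best known protocol for many parties, and it has been open whether the factor $n$ is necessary. This paper shows that it is not. Under the cryptographic assumptions usual in this area, the bias can be reduced to $n^{3/4}/\sqrt r$, up to logarithmic factors. The new protocol tests the cheaters' aborts by betting: aborts that bias the coin enrich a bettor attached to an honest party, and that party is then given more protection. The exponent $3/4$ is exact for the class of protocols considered here.
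\end{abstract}

\section{Introduction}

Consider $n$ parties who have $r$ rounds in which to agree on a random bit. Any number of them, short of all, may be corrupt. The corrupt parties may abort after seeing something that they dislike, and the honest parties must produce a common bit regardless. \citet{Cleve:1986} showed that a bias of order $1/r$ is unavoidable. The majority protocol of \citet{Awerbuch:1985}, analysed by Cleve, has bias of order $n/\sqrt r$: the parties flip many small coins and take their majority, and each corrupt party can veto one of the small coins by aborting.

Much better protocols are known for few parties. \citet{Moran:2009} attain Cleve's bound for $n=2$, and \citet{Haitner:2017} come within a factor of $\log^3r$ of it for $n=3$. \citet{Beimel:2010} and \citet{Alon:2016} have similar results for a constant number of parties of which fewer than $2/3$ and $3/4$, respectively, are corrupt. With no restriction on the number of corruptions, \citet{Buchbinder:2017} improve on majority for $n\le\frac12\log\log r$. In their list of open problems (Sect.~1.5) they point out that for all larger $n$ majority is still the best protocol.

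For many parties the dependence on $r$ is essentially known. \citet{Beimel:2018} prove that every protocol with $n^k\ge r$ can be biased by about $1/(\sqrt r\log^kr)$. What separates this from the majority protocol is the factor $n$. That factor can be avoided when a constant fraction of the parties are honest (see Sect.~1.3.1 of their paper), but I know of no published improvement to it when only one party is guaranteed to be honest. It might well seem necessary, since the corrupt parties have $n-1$ vetoes and each is worth about $1/\sqrt r$.

The main result of this paper is a protocol with bias
\begin{equation}\label{eq:main}
  O\left(\frac{n^{3/4}(\log r)^{1/4}(\log n)^{1/2}}{\sqrt r}\right)
\end{equation}
against any number of corruptions. This is a polynomial improvement on majority whenever $n=r^a$ with $0<a<2/3$. In particular, a small constant bias takes $O(n^{3/2}\log^{3/2}n)$ rounds rather than order $n^2$. I do not determine the best exponent of $n$ over all protocols.

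Section~\ref{sec:basic} describes the model and the majority protocol. In Sect.~\ref{sec:mask} each small coin is released under masks held by the parties. This does not help by itself, but it creates something to bet on. Section~\ref{sec:bet} adds the bettors. Section~\ref{sec:bias} states \eqref{eq:main} precisely, together with a matching lower bound for masked protocols, and Sect.~\ref{sec:conclusion} concludes. The proofs are in Appendix~\ref{app:proofs}, and the cryptographic implementation is in Appendix~\ref{app:crypto}.

The betting framing follows \citet{Vovk:2023}. That paper tests a forecaster whose revisions are driven by information that never appears in the protocol. A player called Sceptic trades futures contracts on observable quantities, and the test is valid whatever the hidden information is. The application to decision making (Sect.~6 there) is a dichotomy: either the regret is small or Sceptic becomes rich. Here the hidden information is the vetoed coin, which the honest parties never see. We will design an observable contract whose payoff tracks that coin, and obtain a similar dichotomy: either the vetoes do little harm or an honest party's Sceptic becomes rich. We then feed the Sceptics' results back into the protocol.

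Several other ideas are borrowed. Protecting a coin by noisy backup values is due to \citet{Haitner:2017} and \citet{Buchbinder:2017}. Identifying a participant by correlating a decision with that participant's private noise is the principle of fingerprinting codes and tracing attacks \citep{Tardos:2003,Dwork:2015,Steinke:2015}. Statistical scores have been used to detect corrupt parties in Byzantine agreement \citep{King:2016,Huang:2023}; our scores detect an honest party instead.

\subsection{Notation and terminology}

A \emph{fair sign} takes the values $\pm1$ with equal probabilities. Different fair signs are independent, and an empty sum is $0$. We will use two standard facts about a sum $\xi$ of $m\ge1$ fair signs:
\begin{equation}\label{eq:signs}
  \E e^{\theta\xi}\le e^{\theta^2m/2}\quad(\theta\in\mathbb R),
  \qquad
  \max_x\P(\xi=x)\le1/\sqrt m.
\end{equation}
The \emph{bias} of a protocol is the supremum, over all attacks, of $\lvert\P(\text{output}=1)-1/2\rvert$. The \emph{public record} is everything that has been announced to all parties so far.

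\subsection{Dramatis personae}

Besides the parties $1,\dots,n$, where $n\ge2$, we will meet three kinds of players.
\begin{itemize}
\item Adversary chooses a proper subset of the parties at the outset and controls it. These parties are \emph{corrupt}, and the others are \emph{honest}.
\item Dealer computes on the parties' behalf. She stands in for a cryptographic subprotocol and is removed in Appendix~\ref{app:crypto}.
\item Sceptic $j$ bets on the values dealt to party $j$. He is imaginary: his moves depend only on the public record, so every party can keep his accounts.
\end{itemize}

\section{Basic coin-flipping picture}\label{sec:basic}

There is a public set $S$ of \emph{active} parties, which initially contains everybody. Each round is of one of two types.
\begin{itemize}
\item In a \emph{call}, Dealer may collect inputs from the active parties, and she computes a message for each of them. Adversary sees the corrupt parties' messages first. He then either allows delivery or \emph{cancels} the call. To cancel it he must publicly name an active corrupt party, which is removed from $S$. The honest parties then learn only that name. Dealer remembers nothing between calls.
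\item In a \emph{broadcast}, each active party announces a prescribed value. After hearing the honest parties, Adversary may keep any corrupt parties silent, and they are removed from $S$.
\end{itemize}
A value received from Dealer can be withheld but not altered, and withholding an input counts as cancelling the call. Adversary's computing power is unlimited. This is the model of fail-stop parties with secure computation with abort used by, e.g., \citet[Sect.~1.2]{Buchbinder:2017}.

In this picture the majority protocol looks as follows, $N$ being odd.

\begin{protocol}\label{prot:majority}\ \\
\I1 $X:=0$\\
\I1 FOR $t=1,\dots,N$:\\
\I3 Dealer sends the same fair sign $c_t$ to all active parties\\
\I3 IF the call is not cancelled: $X:=X+c_t$\\
\I1 The output is $1$ if $X>0$ and $0$ otherwise.
\end{protocol}

\noindent
Adversary can move $X$ by at most $n-1$, and he can do so by cancelling negative coins. The standard deviation of $\sum_tc_t$ is $\sqrt N$, so the bias is of order $n/\sqrt N$ when $n\le\sqrt N$. The public record says nothing about the cancelled coins, and so the remaining parties cannot tell a harmful veto from a harmless one.

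\section{Masking the coins}\label{sec:mask}

We now let each coin be a sum of $M$ fair signs and release it in two stages. Both $N$ and $M$ are odd. In each line below, $S$ is the active set at that moment.

\begin{protocol}\label{prot:masked}\ \\
\I1 $X:=0$\\
\I1 FOR $t=1,\dots,N$:\\
\I3 integers $m_{t,j}\ge0$, $j\in S$, are computed from the public record\\
\I3 \emph{Deal} (call): each $j\in S$ privately gets a sum $\xi_{t,j}$ of $m_{t,j}$ fair signs\\
\I3 IF the deal is not cancelled:\\
\I5 \emph{Quote} (call): Dealer collects the $\xi_{t,j}$, draws a sum $c_t$ of $M$ fair signs,\\
\I8 and sends $q_t:=c_t+\sum_{j\in S}\xi_{t,j}$ to all active parties\\
\I5 \emph{Opening} (broadcast): each $j\in S$ announces $\xi_{t,j}$\\
\I5 IF the quote was not cancelled: $X:=X+q_t-\sum_{j\in S}\xi_{t,j}$\\
\I1 The output is $1$ if $X>0$ and $0$ otherwise.
\end{protocol}

\noindent
We call $\xi_{t,j}$ the \emph{mask} of party $j$ and $m_{t,j}$ its \emph{size}. From now on, a \emph{veto} is a cancelled quote. The opening takes place even after a veto. The protocol takes at most $3N$ rounds, and all honest parties get the same output, as it is a function of the public record.

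It is convenient to imagine that $c_t$ is drawn at every step, even when the deal is cancelled, and to set $Z:=c_1+\dots+c_N$. The number $X$ is a running forecast of $Z$. If nobody misbehaves, the final value of $X$ is $Z$, and the output is exactly uniform. In general, let $U$ be the set of steps with a cancelled deal, and let $V$ be the set of steps with a veto. Let $Y$ be the sum of the masks withheld at the openings of the remaining steps. At the end,
\begin{equation}\label{eq:account}
  X-Z=Y-\sum_{t\in U}c_t-\sum_{t\in V}c_t,
  \qquad
  \lvert U\rvert+\lvert V\rvert\le n-1.
\end{equation}

\subsection{What the masks buy}

The following rough calculation only serves to explain the design. Suppose all masks have size $1$. Then $\lvert Y\rvert<n$, which is to be compared with $\sqrt{NM}$, the standard deviation of $Z$. So a large $M$ makes withholding unimportant. But such small masks hardly hide the coin. The vetoes can still shift $X$ by about $n\sqrt M$, which gives the same bias as before.

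The gain is in the evidence. If party $h$ is honest, Adversary sees at best $c_t+\xi_{t,h}$. When he selects steps with low $c_t$, he also selects steps with slightly low $\xi_{t,h}$, and this mask is opened after the veto. A shift of size $L$ in $X$ shows up as a shift of size $L/M$ in the total of $h$'s opened masks. Chance fluctuations of that total are about $\sqrt n$, so any damage beyond $M\sqrt n$ will be noticed. Balancing $M\sqrt n$ against $n$ suggests $M\approx\sqrt n$ and a bias of $n^{3/4}/\sqrt N$.

\section{Testing vetoes by betting}\label{sec:bet}

Regard the mask $\xi_{t,j}$ as a futures contract that is settled at the opening. Its public price is $0$, and this price remains fair after a veto if the veto was unrelated to the masks. Sceptic $j$ tests the price by buying $1/m_{t,j}$ contracts after every veto. We allow his capital $\K_j$ to be negative, since a large loss is a large gain for the opposite position. When $\lvert\K_j\rvert$ becomes large, the account is closed and the size of $j$'s mask is doubled.

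Let $N\ge3$, and set
\begin{equation}\label{eq:parameters}
  \lambda:=\lceil\log_2(N+1)\rceil,\quad
  \ell:=\lceil\log_2(10n)\rceil,\quad
  \tau:=2\sqrt{n\lambda},\quad
  M^*:=\frac{1}{\ell}\sqrt{\frac n\lambda}.
\end{equation}
Let $M$ be the largest odd integer not exceeding $\max(1,M^*)$.

\begin{protocol}\label{prot:final}\ \\
\I1 $X:=0$; $m_j:=1$ and $\K_j:=0$ for all $j$\\
\I1 FOR $t=1,\dots,N$:\\
\I3 play step $t$ of Protocol~\ref{prot:masked} with $m_{t,j}:=m_j$\\
\I3 IF there was a veto, FOR each $j$ that opened its mask:\\
\I5 $\K_j:=\K_j+\xi_{t,j}/m_j$\\
\I5 IF $\lvert\K_j\rvert\ge\tau$ and $m_j<5n$: $m_j:=2m_j$ and $\K_j:=0$\\
\I1 The output is $1$ if $X>0$ and $0$ otherwise.
\end{protocol}

\subsection{An honest party's Sceptic tracks the vetoed coins}

For an honest party $h$, the total gain of Sceptic $h$ over all his accounts is
\[
  C_h:=\sum_{t\in V}\xi_{t,h}/m_{t,h}.
\]
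The first proposition (proved in Sect.~\ref{subsec:hedge}) says that this visible quantity replicates the invisible last term of \eqref{eq:account}, whatever Adversary does.

\begin{proposition}\label{prop:hedge}
In Protocol~\ref{prot:final}, for any strategy of Adversary and any honest party $h$, with probability at least $1-2/(N+1)$,
\[
  \Bigl\lvert\sum_{t\in V}c_t-MC_h\Bigr\rvert<2M\sqrt{2n\lambda}.
\]
\end{proposition}

\noindent
So each further $M\tau$ or so of damage costs Adversary a doubling of $m_h$. A larger mask hides the coin better, and so the next doubling is harder for him to bring about.

\subsection{The Sceptics cannot all be rich}

Adversary knows the corrupt parties' masks, and he can time his vetoes so as to enrich their Sceptics. This is dangerous, since a corrupt party with a large mask can withhold it. But the only way to influence the Sceptics' gains is to choose fewer than $n$ of the $N$ steps, and this choice has limited power. The next proposition is proved in Sect.~\ref{subsec:budget}.

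\begin{proposition}\label{prop:budget}
In Protocol~\ref{prot:final}, for any strategy of Adversary, with probability at least $1-1/(N+1)$ the final mask sizes of all parties, active or not, satisfy $\sum_{j=1}^nm_j<5n$.
\end{proposition}

\noindent
We will use this bound twice. It gives $\lvert Y\rvert<5n$, and it limits the number of doublings of $m_h$ to $O(\log n)$.

\begin{remark}
The protocol never decides who is honest, and it never removes a party on statistical evidence. A rich Sceptic only earns his party a larger mask. This is why we can tolerate $n-1$ corrupt parties.
\end{remark}

\section{Bias of masked protocols}\label{sec:bias}

\subsection{An upper bound}

The main result is proved in Sect.~\ref{subsec:main}.

\begin{theorem}\label{thm:main}
Let $n\ge2$, and let $N\ge3$ be odd. Protocol~\ref{prot:final} takes at most $3N$ rounds and, against an Adversary who corrupts up to $n-1$ parties, has bias at most
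\[
  \frac{9\,n^{3/4}\lambda^{1/4}\ell^{1/2}}{\sqrt N}.
\]
\end{theorem}

\noindent
The ratio of this bound to $n/\sqrt N$ is of order $(\lambda\ell^2/n)^{1/4}$. So the improvement on majority begins as soon as $n$ exceeds a large multiple of $\log N\,(\log\log N)^2$.

Dealer can be replaced by standard cryptography. Assumption~\ref{ass:mpc} in Appendix~\ref{app:crypto} states what is needed, and that appendix proves the following corollary.

\begin{corollary}\label{cor:crypto}
Under Assumption~\ref{ass:mpc} there is a constant $r_0$ with the following property. For all $n\ge2$ and $r\ge r_0$ that are polynomially bounded in the security parameter, there is a polynomial-time $n$-party $r$-round coin-flipping protocol whose bias is at most \eqref{eq:main} plus a negligible term. This holds against all polynomial-time adversaries that corrupt up to $n-1$ parties and deviate arbitrarily.
\end{corollary}

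\subsection{The exponent $3/4$ is exact for masked protocols}

Could a cleverer use of the public record give a better exponent? For Protocol~\ref{prot:masked} it cannot.

\begin{proposition}\label{prop:lower}
There are constants $c>0$ and $n_0$ such that, for all $n\ge n_0$, all odd $N\ge n^{3/2}$, all odd $M$, and every rule for computing the mask sizes from the public record, Protocol~\ref{prot:masked} has bias at least $c\,n^{3/4}/\sqrt N$.
\end{proposition}

\noindent
The attack (Sect.~\ref{subsec:lower}) withholds a mask when some mask is large. Otherwise it vetoes at random, leaning on the quote so slightly that the honest party cannot be traced. Randomizing an attack so as to conceal the honest party's identity is an idea of \citet[Sect.~1.1.2]{Beimel:2018}.

\section{Conclusion}\label{sec:conclusion}

The factor $n$ in the bias of the majority protocol is not inherent in fair coin flipping. Adversary can act only on what he sees, and what he sees can be made to depend on the honest parties' private noise. Betting on that noise after each abort reveals the damage, and larger masks then limit it.

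The optimal dependence on $n$ remains open, since Proposition~\ref{prop:lower} covers only protocols with one layer of additive masks. It would also be interesting to know whether majority can be beaten using one-way functions alone. Our quote requires secure computation, whereas the majority protocol needs only commitments.

\appendix

\section{Proofs}\label{app:proofs}

For the upper bounds we may fix Adversary's random choices, so that he is deterministic. All of Dealer's randomness is drawn in advance. For each step $t$ there are $M$ fair signs with sum $c_t$, and for each $t$ and $j$ there is an infinite sequence of fair signs whose first $m_{t,j}$ terms sum to $\xi_{t,j}$. Together these are the \emph{signs of step $t$}. Everything that happens before step $t$ is a function of the signs of the earlier steps.

\subsection{A betting inequality}

We use the following form of the inequality of \citet{Hoeffding:1963}; see \citet[Chap.~3]{Shafer:2019} for its interpretation in terms of betting.

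\begin{lemma}\label{lem:bet}
Let $\G_1\subseteq\dots\subseteq\G_{N+1}$ be $\sigma$-algebras, and let $v>0$. Let $I_t\in\{0,1\}$ be $\G_t$-measurable, with $\sum_tI_t\le n$. Let $D_t$ be $\G_{t+1}$-measurable, and suppose that $\E(e^{\theta D_t}\mid\G_t)\le e^{\theta^2v/2}$ on $\{I_t=1\}$ for all real $\theta$. Then, for all $a>0$,
\[
  \P\biggl(\max_{s\le N}\Bigl\lvert\sum_{t\le s}I_tD_t\Bigr\rvert\ge a\biggr)
  \le2\exp\left(-\frac{a^2}{2nv}\right).
\]
\end{lemma}

\begin{proof}
The process $\exp\bigl(\sum_{t\le s}I_t(\theta D_t-\theta^2v/2)\bigr)$ is a nonnegative supermartingale starting from $1$. For $\theta:=a/(nv)$ it is at least $\exp(a^2/(2nv))$ whenever $\sum_{t\le s}I_tD_t\ge a$. Apply Ville's inequality, and repeat the argument with $-\theta$.
\end{proof}

\noindent
Notice that $e^{-\lambda}\le1/(N+1)$ by \eqref{eq:parameters}.

\subsection{Proof of Proposition~\ref{prop:hedge}}\label{subsec:hedge}

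For $t\le N$, let $\G_t$ be generated by
\begin{itemize}
\item the signs of all steps before $t$,
\item the mask signs of step $t$ for all parties other than $h$, and
\item the sum $c_t+\xi_{t,h}$.
\end{itemize}
Let $\G_{N+1}$ be generated by all signs. These $\sigma$-algebras increase. The quote $q_t$ is $\G_t$-measurable, and so is everything else that Adversary has seen when he decides on a veto at step $t$. Hence $I_t:=1_{\{t\in V\}}$ is $\G_t$-measurable.

The size $m_{t,h}$ is determined by the earlier steps. Given $\G_t$, the $M+m_{t,h}$ signs that make up $c_t$ and $\xi_{t,h}$ are exchangeable, because we have conditioned only on their sum. They therefore have equal conditional means, and
\[
  \frac{\E(c_t\mid\G_t)}{M}=\frac{\E(\xi_{t,h}\mid\G_t)}{m_{t,h}}.
\]
So $D_t:=c_t-M\xi_{t,h}/m_{t,h}$ has conditional mean $0$. It is $\G_{t+1}$-measurable, and $\lvert D_t\rvert\le2M$. By Hoeffding's lemma, the condition of Lemma~\ref{lem:bet} holds with $v:=4M^2$.

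Since $\sum_tI_tD_t=\sum_{t\in V}c_t-MC_h$, it remains to take $a:=2M\sqrt{2n\lambda}$. The probability of failure is at most $2e^{-\lambda}\le2/(N+1)$.

\subsection{Proof of Proposition~\ref{prop:budget}}\label{subsec:budget}

Fix a nonrandom set $T\subseteq\{1,\dots,N\}$ with $\lvert T\rvert\le n-1$. For each party $j$, consider the imaginary run in which $j$ is never removed and the update of $(\K_j,m_j)$ in Protocol~\ref{prot:final} is performed exactly at the steps in $T$. Let $\mu_j(T)$ be the final value of $m_j$ in this run. It depends only on the mask signs of party $j$, and so $\mu_1(T),\dots,\mu_n(T)$ are independent.

In the actual play, the updates of party $j$ coincide with those of its imaginary run for $T=V$ until $j$ is removed, and then they stop. Sizes never decrease, so the final $m_j$ is at most $\mu_j(V)$. It therefore suffices to bound $\sum_j\mu_j(T)$ for all $T$ simultaneously.

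Let $m$ be a power of $2$. We apply Lemma~\ref{lem:bet} to the imaginary run as follows:
\begin{itemize}
\item $\G_t$ is generated by the signs of the steps before $t$;
\item $I_t$ indicates that $t\in T$ and that $j$'s size at step $t$ is $m$;
\item $D_t$ is the average of $j$'s first $m$ mask signs at step $t$.
\end{itemize}
By \eqref{eq:signs} we can take $v:=1/m$. While the size is $m$, the capital $\K_j$ equals the partial sum of the $I_tD_t$. The size can double only if this partial sum reaches $\tau$ in absolute value. Hence
\[
  \P(\mu_j(T)\ge2m)\le2\exp\left(-\frac{\tau^2m}{2n}\right)=2e^{-2\lambda m}.
\]

Set $w_j:=\mu_j(T)$ if $\mu_j(T)>1$, and $w_j:=0$ otherwise. Then
\[
  \E e^{\lambda w_j/2}
  \le1+\sum_{m=1,2,4,\dots}e^{\lambda m}\cdot2e^{-2\lambda m}
  \le1+2\sum_{i=1}^\infty(N+1)^{-i}
  =1+\frac2N\le2.
\]
By independence and Markov's inequality,
\[
  \P\Bigl(\sum_jw_j\ge4n\Bigr)\le2^ne^{-2n\lambda}\le2^n(N+1)^{-2n}.
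\]
There are at most $(N+1)^{n-1}$ sets $T$. So the probability that $\sum_jw_j\ge4n$ for at least one of them is at most $2^n(N+1)^{-n-1}\le1/(N+1)$. Outside this event, $\sum_j\mu_j(T)\le n+\sum_jw_j<5n$ for every $T$.

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:main}

Fix an honest party $h$. We first deal with the cancelled deals. Adversary decides on them before $c_t$ is used. So Lemma~\ref{lem:bet} applies with $I_t:=1_{\{t\in U\}}$, $D_t:=c_t$, and $v:=M$, where $\G_t$ is generated by the signs of the earlier steps and the mask signs of step $t$. With probability at least $1-2/(N+1)$,
\begin{equation}\label{eq:deals}
  \Bigl\lvert\sum_{t\in U}c_t\Bigr\rvert<\sqrt{2nM\lambda}\le M\sqrt{2n\lambda}.
\end{equation}

Let $E$ be the event that \eqref{eq:deals} and the conclusions of Propositions~\ref{prop:hedge} and~\ref{prop:budget} all hold. Then $\P(E)\ge1-5/(N+1)$. We bound the terms of \eqref{eq:account} on $E$.

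\emph{Withheld masks.} A party withholds a mask at most once, and $\lvert\xi_{t,j}\rvert\le m_{t,j}$. Hence $\lvert Y\rvert\le\sum_jm_j<5n$.

\emph{The gain of Sceptic $h$.} We have $m_h<5n$ throughout. So his account is closed whenever $\lvert\K_h\rvert$ reaches $\tau$, and he uses at most $\log_2(5n)+1\le\ell$ accounts, counting the last one. Each bet changes $\K_h$ by at most $1$, so each account ends with absolute value below $\tau+1\le3\sqrt{n\lambda}$. Therefore $\lvert C_h\rvert\le3\ell\sqrt{n\lambda}$.

\emph{Lost coins.} Combining the last bound with \eqref{eq:deals} and Proposition~\ref{prop:hedge}, and using $3\sqrt2\le5\le\ell$, we get
\[
  \Bigl\lvert\sum_{t\in U\cup V}c_t\Bigr\rvert
  \le3M\sqrt{2n\lambda}+3\ell M\sqrt{n\lambda}
  \le4\ell M\sqrt{n\lambda}.
\]
If $M^*\ge1$, then $M\le M^*$, and the right-hand side is at most $4n$. If $M^*<1$, then $M=1$, and the left-hand side is trivially at most $n-1$.

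Thus $\lvert X-Z\rvert<9n$ on $E$. On this event the output is $1$ if $Z\ge9n$ and $0$ if $Z\le-9n$. The variable $Z$ is a sum of $NM$ fair signs, so it is symmetric and takes only odd values. By \eqref{eq:signs},
\[
  \left\lvert\P(\text{output}=1)-\frac12\right\rvert
  \le\P(0<Z<9n)+\frac5{N+1}
  \le\frac{4.5\,n}{\sqrt{NM}}+\frac5{N+1}.
\]

Set $B:=n/\sqrt{M^*}=n^{3/4}\lambda^{1/4}\ell^{1/2}$, and notice that $B>3$. Since $M\ge M^*/3$, the first addend is at most $4.5\sqrt3\,B/\sqrt N<8B/\sqrt N$. The second is at most $2.5/\sqrt N<B/\sqrt N$. This completes the proof.

\subsection{Proof of Proposition~\ref{prop:lower}}\label{subsec:lower}

Assume $n\ge256$, and set
\[
  k:=\lfloor n/10\rfloor,\qquad
  a:=n^{-1/4}\sqrt M,\qquad
  \rho:=n^{-1/4}/4.
\]
Let $\phi(x)$ be $x/\sqrt M$ clipped to $[-1,1]$. The attack is confined to the first $k$ steps and never cancels a deal.

Call step $t$ \emph{heavy} if some active party has $m_{t,j}>a^2$; in this case the first such party is \emph{designated}. Otherwise call the step \emph{light} and designate the first active party. The designated party is determined by the public record before the step.

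For each $h\in\{0,1,\dots,n\}$ consider an imaginary attacker who can make any party misbehave and who acts as follows.
\begin{itemize}
\item At a heavy step, the designated party withholds its mask if the mask is positive.
\item At a light step, the quote is vetoed in the name of the designated party with probability $\frac12-\rho\phi(c_t+\xi_{t,h})$. Here $\xi_{t,h}:=0$ if $h=0$ or $h$ is inactive.
\end{itemize}
Let $P_h$ be the resulting distribution of the signs and decisions of the first $k$ steps.

\emph{Choice of the honest party.} At a light step, the veto probabilities $p$ under $P_h$ and $p'$ under $P_0$ lie in $[1/4,3/4]$ and differ by at most $\rho\lvert\xi_{t,h}\rvert/\sqrt M$. The Kullback--Leibler divergence between the two decisions is at most
\[
  \frac{(p-p')^2}{p'(1-p')}\le\frac{16\rho^2\xi_{t,h}^2}{3M}.
\]
Given the past, $\xi_{t,h}^2$ has mean at most $a^2$ at a light step, so this bound has mean at most $1/(3n)$. By the chain rule, the divergence of $P_h$ from $P_0$ is at most $k/(3n)\le1/30$. By Pinsker's inequality, their total variation distance is below $0.13$.

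At most $k$ parties are ever designated. So some $h\ge1$ is designated with $P_0$-probability at most $0.1$, and hence with $P_h$-probability below $1/4$.

Let Adversary corrupt everybody except this $h$. He imitates the imaginary attacker until $h$ is designated or step $k$ is over, and from then on he behaves honestly. He can do this because he can compute $c_t+\xi_{t,h}$ from the quote and the corrupt parties' masks. With probability more than $3/4$ the attack lasts for all $k$ steps.

\emph{The gain at each step.} While the attack lasts, define $g_t$ as follows, and set $g_t:=0$ afterwards.

At a heavy step with designated party $j$, let $g_t:=\min(\max(\xi_{t,j},0),a)$. A sum $\xi$ of $m\ge1$ fair signs has $\E\xi^4\le3m^2$. By the Paley--Zygmund inequality and symmetry, $\P(\xi\ge\sqrt m/2)\ge3/32$. So the conditional mean of $g_t$ given the past is at least $3a/64$.

At a light step, let $g_t:=-c_t$ if there is a veto and $g_t:=0$ otherwise. Put $u:=c_t/\sqrt M$. Since $\min(u^2,\lvert u\rvert)\ge u^2-u^4/6$ and $\E u^4\le3$, we have $\E(c_t\phi(c_t))\ge\sqrt M/2$. The conditional mean of $g_t$ is therefore
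\[
  \rho\,\E\bigl(c_t\phi(c_t+\xi_{t,h})\bigr)
  \ge\rho\left(\frac{\sqrt M}{2}-\frac{\E\lvert c_t\rvert\,\E\lvert\xi_{t,h}\rvert}{\sqrt M}\right)
  \ge\rho\left(\frac{\sqrt M}{2}-a\right)\ge\frac a{16},
\]
where the expectations are conditional on the past.

In both cases $g_t$ has conditional mean at least $a/22$ and conditional second moment at most $M$. Write $\sum_{t\le k}g_t=A+L$, where $A$ is the sum of the conditional means. Then $A\ge0$ always, and $A\ge b:=ka/22$ if the attack lasts for all $k$ steps. By the orthogonality of martingale differences, $\E\lvert L\rvert\le\sqrt{kM}$.

\emph{From gain to bias.} Let $X_k$ be the value of $X$ after step $k$, and let $Z_k:=c_1+\dots+c_k$. Let $E$ be the event that the attack lasts for all $k$ steps and $\lvert Z_k\rvert\le\sqrt{NM}$. By Chebyshev's inequality, $\P(E)\ge3/4-k/N>1/2$. Moreover,
\[
  X_k\ge Z_k+A+L\ge Z_k+b1_E+L.
\]
Set $s:=\sqrt{(N-k)M}$ and $F(x):=\P(x+c_{k+1}+\dots+c_N>0)$. The function $F$ is increasing, the output is $1$ with probability $\E F(X_k)$, and $\E F(Z_k)=1/2$. By \eqref{eq:signs},
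\[
  \lvert F(x+y)-F(x)\rvert\le\frac{\lvert y\rvert/2+1}{s}.
\]
Since $N\ge n^{3/2}$, we have $b\le\sqrt{NM}$. So on $E$ the interval $(-Z_k-b,-Z_k]$ lies in $[-3s,3s]$. By the local central limit theorem, for large $n$ each integer of the right parity in $[-3s,3s]$ is a value of $c_{k+1}+\dots+c_N$ with probability at least $c_1'/s$, where $c_1'>0$ is a universal constant. Hence $F(Z_k+b)-F(Z_k)\ge c_1'(b/2-1)/s$ on $E$. Altogether, for large $n$,
\[
  \P(\text{output}=1)-\frac12
  \ge\frac1s\left(\frac{c_1'}{2}\Bigl(\frac b2-1\Bigr)-\frac{\sqrt{kM}}2-1\right).
\]
For large $n$ we have $b\ge n^{3/4}\sqrt M/250$, which dominates $\sqrt{kM}$ and the constants uniformly in $M$. As $s\le\sqrt{NM}$, the proposition follows.

\section{Removing Dealer}\label{app:crypto}

A protocol computes a functionality \emph{securely with identifiable abort} if it emulates, against polynomial-time adversaries, the following ideal process. The parties give their inputs to a trusted party, and the adversary receives the corrupt parties' outputs. He then either lets the honest parties receive their outputs or names a corrupt party. In the second case every honest party receives only that name.

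\begin{assumption}\label{ass:mpc}
A broadcast channel is available, and one-way functions exist. There is a constant $R$ such that every polynomial-time randomized functionality with polynomially many parties can be computed in $R$ rounds, securely with identifiable abort, against static corruption of all parties but one.
\end{assumption}

\noindent
Secure computation of this kind is the standard tool in the subject. \citet[Sect.~1.2]{Buchbinder:2017} obtain it from oblivious transfer, through the adaptation by \citet{Beimel:2010} of the protocol of \citet{Pass:2004}. We will also use two standard results: one-way functions yield existentially unforgeable signatures \citep{Rompel:1990}, and sequential ideal calls can be replaced by secure protocols at the cost of a negligible change in the output probabilities \citep{Canetti:2000}.

\begin{proof}[Proof of Corollary~\ref{cor:crypto}]
Let $r_0:=3(2R+1)$, and let $N$ be the largest odd integer not exceeding $r/(2R+1)$. We implement each step of Protocol~\ref{prot:final} as follows.
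\begin{itemize}
\item The deal functionality draws the masks and a fresh signature key pair. It gives the verification key to every active party, and it gives party $j$ the mask $\xi_{t,j}$ with a signature on $(j,\xi_{t,j})$. The signing key is discarded.
\item The quote functionality has the verification key as a public parameter and takes the signed masks as inputs. If some input is invalid, it outputs the name of the first offender, and this counts as a veto. Otherwise it draws $c_t$ and outputs $q_t$.
\item At the opening, the parties broadcast their signed masks. An invalid message counts as silence.
\end{itemize}
All sizes are below $10n$, and the test $\lvert\K_j\rvert\ge\tau$ is the comparison $\K_j^2\ge4n\lambda$ of rational numbers. So everything runs in polynomial time.

Suppose first that the two functionalities are ideal. By unforgeability, the probability that a corrupt party ever presents a validly signed value other than its mask is negligible. Apart from this event, the attack can be reproduced by an Adversary in the model of Sect.~\ref{sec:basic}, who generates the keys and signatures himself. He needs an honest party's signed mask only at the opening, and by then he has heard the mask. Hence Theorem~\ref{thm:main} holds up to a negligible term.

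Now replace each ideal call by an $R$-round protocol among the active parties. The calls are sequential and always include all honest parties, so the composition theorem applies. The resulting protocol has at most $(2R+1)N\le r$ rounds, and $N=\Theta(r)$. This gives \eqref{eq:main}.
\end{proof}

\end{document}
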